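# Optimal time for Heisenberg-limited spin squeezing in a dipolar Rydberg atom array

Claude

*Autonomous unpublished manuscript*

**Spin squeezing lowers the projection noise of an atomic ensemble below the standard quantum limit [1–3], but the entanglement it requires takes time to build. In two-dimensional dipolar arrays, squeezing that improves with the atom number $N$ has been observed [4], and Heisenberg scaling has been predicted after a time of order $\sqrt N\ln N$ [5]. Here we determine the shortest possible time, up to a doubly logarithmic factor. We prove that the dipolar XY interaction, combined with fast single-atom rotations and reversals of its sign, produces the squeezing parameter $\xi_R^2=(2+o(1))/N$ in a time $(\ln N)^{\Delta+o(1)}$, where $\Delta=\ln2/\ln(4/3)\approx2.41$. This is asymptotically the smallest value that quantum mechanics allows. The sequence uses no measurement, no atom motion and no atoms outside the array. We also prove that no unitary evolution with dipolar couplings reaches a metrological gain $G$ in less than a time of order $(\ln G)^\Delta$. The same arguments fix the exponent of the Lieb–Robinson light cone for dipolar interactions in two dimensions.**

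Bornet *et al.* [4] quenched a polarized array of up to 100 Rydberg atoms under the dipolar XY model. They measured $\xi_R^2\sim N^{-\nu}$ with $\nu=0.18(2)$, or $0.25(5)$ after correcting for detection errors, and suggested that further pulses might bring the scaling closer to the Heisenberg limit. For the ideal quench, theory gives $\nu\approx2/3$ at accessible sizes [6] and $\nu=2/5$ asymptotically [7]. Using spin-wave theory and semiclassical numerics, Koyluoglu *et al.* [5] found that gap-protected countertwisting approaches $\xi_R^2\approx3.9/N$ in a time of order $\sqrt N\ln N$. They asked whether this time can be lowered to the limit set by locality. In this family of schemes the gain grows only algebraically with time [5,8]. Adaptive circuits reach logarithmic depth [9], but they rely on measurement and feedforward, use about $N$ ancillas, and stop a polylogarithmic factor short of the Heisenberg limit.

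The limit set by locality has itself been uncertain. For $1/r^3$ couplings in the plane, the Hastings–Koma bound [10] says that a signal needs a time at least of order $\ln r$ to travel a distance $r$. It permits a gain that grows exponentially in time [11]. The fastest protocol we know of, due to Tran *et al.* [12], takes a time $(\ln r)^\kappa$ with $\kappa$ close to $\ln3/\ln(4/3)\approx3.82$.

We close this gap from both sides and apply the result to squeezing. First, we prove a speed limit with exponent $\Delta$. Second, we attain this exponent with the native dipolar interaction, in a sequence that ends in an asymptotically optimal squeezed state. Finally, we obtain the optimal time for a prescribed gain, which is independent of the size of the array up to the accuracy of our bounds.

We consider $N=L^2$ spins on a square lattice of unit spacing, with $\hbar=1$ and

$$H_{\rm XY}=-\frac J2\sum_{i<j}\frac{\sigma_i^x\sigma_j^x+\sigma_i^y\sigma_j^y}{r_{ij}^3}.\tag{1}$$

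A *sequence* alternates evolution under $\pm H_{\rm XY}$ with instantaneous single-atom rotations. Its duration is the total evolution time. Local rotations [13] and sign reversal by a change of Rydberg encoding [14,15] have both been demonstrated. With $J_\mu=\frac12\sum_i\sigma_i^\mu$ and $J_\theta=J_z\cos\theta+J_x\sin\theta$, the squeezing parameter and the gain are

$$\xi_R^2=\frac{N\min_\theta{\rm Var}(J_\theta)}{\langle J_y\rangle^2},\qquad G=1/\xi_R^2 .\tag{2}$$

For even $N$, every state obeys $\xi_R^2\ge2/(N+2)$ [3].

Our speed limit covers a much wider class than these sequences.

**Theorem 1.** *Let a pure product state evolve for a time $t$ under arbitrary single-atom terms and arbitrary time-dependent pair terms with $\|h_{ij}(t)\|\le J/r_{ij}^3$. Then*

$$G\le\exp\!\big[600\,(Jt)^{1/\Delta}\big].\tag{3}$$

The proof (see Methods) bounds the quantum Fisher information per atom, so it also applies to GHZ states and to echo readout. The next result shows that the exponent cannot be improved.

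**Theorem 2.** *There are constants $C$ and $L_0$ such that, for every even $L\ge L_0$ and every $\vartheta\in[N^{-1/4},\pi/4]$, a sequence with polynomially many pulses and duration*

$$t\le\frac CJ(\ln N)^\Delta(\ln\ln N)^4\tag{4}$$

*takes $|{\downarrow\cdots\downarrow}\rangle$ to a state with*

$$\xi_R^2\le\frac{2}{N\cos^2\vartheta}\Big(1+C\sqrt{\tfrac{\ln N}N}\Big),\qquad \langle J_y\rangle=\frac N2\,\frac{\sin2\vartheta}{\sqrt2}\,(1+o(1)).\tag{5}$$

Taking $\vartheta=N^{-1/4}$ saturates the bound $2/(N+2)$ asymptotically. Taking $\vartheta=\pi/6$ gives $\xi_R^2\simeq2.67/N$ with 61% of the full spin length.

**Corollary.** *For even $L\ge L_0$ and $3\le G\le N/3$, let $t^\star$ be the infimum of the durations of sequences that reach gain at least $G$. With positive constants independent of $N$ and $G$,*

$$c\,(\ln G)^\Delta\le Jt^\star\le C'(\ln G)^\Delta(\ln\ln G)^4.\tag{6}$$

The value of $\Delta$ has a simple origin. Two aligned blocks of side $\ell$, a distance $r$ apart, interact with energy of order $J\ell^4/r^3$. They can therefore exchange a bit in constant time when $\ell=r^{3/4}$. The bit must be amplified over the sending block and then collected from the receiving block, which suggests $t(r)=2t(r^{3/4})$ and hence $t\propto(\ln r)^\Delta$. The same exponent governs distances in classical long-range percolation [16–18], which guided our analysis. The recursion of Ref. [12] makes three calls at each scale. We reduce this to two by preparing all receiving blocks in advance. For the speed limit, we show that quantum influence saturates within a ball as classical infection does, which the usual Lieb–Robinson expansion does not take into account.

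To turn fast communication into squeezing, we set aside $O(\sqrt{N\ln N})$ atoms as a reserve. The other atoms form a coherent spin state, and their magnetization is coherently subtracted from that of the reserve. This cancels the projection noise of $J_z$. A small superposition placed in the reserve beforehand keeps the mean spin nonzero.

These results are asymptotic and assume noiseless control. The constants are very large, and the pulse rate grows polynomially with $N$, so the sequence offers no advantage at present array sizes. It also needs local addressing, which Refs. [4,5] do not. Sign reversal is less essential: without it, Eq. (5) is still reached in a time $O((\ln N)^{3.81}/J)$ (see Methods).

In conclusion, the best gain available to a controlled dipolar array grows as a stretched exponential in time, with exponent $1/\Delta\approx0.415$, until it meets the Heisenberg limit. This answers the question of Ref. [5] for dipolar arrays with local control. Three problems remain. First, the factor $(\ln\ln N)^4$ may be removable. Second, we do not know how closely global pulses alone can approach Eq. (3). Finally, decoherence or a bound on the Rabi frequency may change the optimal strategy.

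## Methods

### A. Speed limit

*Influences* – Let $\mathbb E_i$ average an operator over conjugation by all unitaries on atom $i$, and let $\mathbb E_X=\prod_{i\in X}\mathbb E_i$. These maps commute and do not increase the operator norm. Define the vector $I(A)$ by $I_i(A)=\|A-\mathbb E_iA\|$. Its largest entry is, up to a constant, the Lipschitz constant of Ref. [19]. We have

$$I_i(A)\le2\|A\|,\qquad\|A-\mathbb E_XA\|\le\sum_{j\in X}I_j(A),\qquad I(\mathbb E_XA)\le I(A),\tag{7}$$

and $I_j(\mathbb E_XA)=0$ for $j\in X$. Vector inequalities are entrywise. Single-atom unitaries leave $I$ unchanged.

Write $|i-j|$ for the maximum-norm distance and set $f_{ij}=r_{ij}^{-3}$, $f_{ii}=0$. At most $8k$ sites lie at distance $k$ from a given site, so

$$\sum_jf_{ij}\le14,\qquad\sum_{j:|i-j|>\lambda}f_{ij}\le16/\lambda\quad(\lambda>0).$$

*One time step* – Let $\dot A=i[H,A]$. The commutator with any term of $H$ other than the pair terms $h_{ij}$ at atom $i$ commutes with $\mathbb E_i$. Those other terms therefore only rotate $A-\mathbb E_iA$ unitarily. Since $h_{ij}$ commutes with $\mathbb E_i\mathbb E_jA$, the upper derivative obeys

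$$\dot I_i\le2\sum_j\|[h_{ij},A]\|\le4J\sum_jf_{ij}(I_i+I_j).\tag{8}$$

A *step* $\Phi$ is conjugation by any evolution allowed in Theorem 1, including instantaneous rotations, of duration $\tau=1/(112J)$. Equation (8) gives

$$I(\Phi A)\le P\,I(A),\qquad P=e^{1/2}e^{f/28}.$$

Split $P=P_{\le\lambda}+P_{>\lambda}$ according to whether $|i-j|\le\lambda$. For these nonnegative matrices, $\|\cdot\|$ denotes the largest row sum. A path of $n$ jumps with displacement above $\lambda$ contains a jump longer than $\lambda/n$. Hence

$$\|P_{>\lambda}\|\le e^{1/2}\sum_{n\ge1}\frac{n\,14^{n-1}}{28^n\,n!}\,\frac{16n}\lambda=\frac{6e}{7\lambda}\le\frac3\lambda.\tag{9}$$

Let $\beta^A_i(u)$ be the supremum of $I_i(\Phi_u\cdots\Phi_1A)$ over all choices of $u$ steps, so that $\beta^A(0)=I(A)$. It is subadditive in $A$ and at most $2\|A\|$. We also have

$$\beta^{\mathbb E_XA}(u)\le\beta^A(u).\tag{10}$$

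For $u=0$ this is Eq. (7). For $u\ge1$, $\mathbb E_XA$ is an average of single-atom conjugates of $A$, and each conjugation can be absorbed into $\Phi_1$.

*Resummation* – Call a family of nonnegative matrices $M_0=\mathbb 1,M_1,\dots,M_k$ *$\lambda$-admissible* if $(M_v)_{ij}=0$ whenever $|i-j|>v\lambda$, and if for every $A$ and every $u\le k$

$$\beta^A(u)\le M_u\,\beta^A(0)+\sum_{v=0}^{u-1}M_v\,P_{>\lambda}\,\beta^A(u-1-v).\tag{11}$$

Two operations preserve admissibility.

**Lemma 1 (raising the cutoff).** *Let $M_0,\dots,M_k$ be $\lambda$-admissible, let $\lambda'\ge\lambda$, and set $Q=P_{>\lambda}-P_{>\lambda'}$. Then the family defined by*

$$M'_u=M_u+\sum_{v=0}^{u-1}M_v\,Q\,M'_{u-1-v}\tag{12}$$

*is $\lambda'$-admissible.*

*Proof.* We use induction on $u$. Since $Q$ has range at most $\lambda'$, $M'_u$ has range at most $u\lambda'$. In Eq. (11), write $P_{>\lambda}=P_{>\lambda'}+Q$. Bound each $\beta^A(u-1-v)$ that follows $Q$ by the inductive hypothesis. The coefficient of $\beta^A(0)$ in the initial term becomes $M'_u$. The coefficient of $P_{>\lambda'}\beta^A(u-1-w)$ becomes $M_w+\sum_{v<w}M_vQM'_{w-1-v}=M'_w$. ∎

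**Lemma 2 (saturation).** *A $\lambda$-admissible family $M_0,\dots,M_k$ remains admissible when extended by the matrix with $(M_{k+1})_{ij}=2$ for $|i-j|\le(k+1)\lambda$ and zero otherwise.*

*Proof.* Apply Eq. (11) with $u=k$ to $\Phi A$. Use $I(\Phi A)\le PI(A)$ and $\beta^{\Phi A}(u)\le\beta^A(u+1)$, and take the supremum over $\Phi$. This gives, for every $A$,

$$\beta^A(k+1)\le M_kP_{\le\lambda}\,I(A)+\sum_{v=0}^kM_vP_{>\lambda}\,\beta^A(k-v).\tag{13}$$

Fix $i$, let $X$ be the ball of radius $(k+1)\lambda$ about $i$, and split $A=(A-\mathbb E_XA)+\mathbb E_XA$. By Eq. (7), the first part contributes at most $2\sum_{j\in X}I_j(A)$ to $\beta_i^A(k+1)$.

Apply Eq. (13) to the second part. Row $i$ of $M_kP_{\le\lambda}$ is supported in $X$, where $I(\mathbb E_XA)$ vanishes, so the first term is zero. By Eq. (10), the remaining sum is bounded by the corresponding sum for $A$. Adding the two parts gives Eq. (11) for $u=k+1$. ∎

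*Choice of scales* – Let $\eta=1/\Delta$, so that $2^\eta=4/3$. Define

$$\psi(y)=40y^\eta-8\ln y-32,\qquad V(k)=e^{\psi(k+1)},\qquad\lambda_k=\frac{\sqrt{V(k)}}{5(k+1)}.$$

We have $40\eta(1-\eta)>8$ and $20\eta>8$. For $y\ge1$, it follows that $\psi$ is concave and increasing. It also follows that $V(k)\ge e^8$ and that $\lambda_k$ increases with $k$. The function

$$2\psi(y/2)-\psi(y)=20y^\eta-8\ln y+16\ln2-32$$

is increasing too. For $0\le v<u\le k$, concavity and this monotonicity give

$$\frac{V(v)V(u-1-v)}{V(u)}\le e^{2\psi((k+1)/2)-\psi(k+1)}=\Big(\frac2e\Big)^{16}\frac{\sqrt{V(k)}}{(k+1)^4}\le\frac{\sqrt{V(k)}}{30(k+1)^4}.$$

Summing over $v$ and using $k(k+2)\le(k+1)^2$, we obtain

$$\frac3{\lambda_k}\sum_{v<u}V(v)V(u-1-v)\le\epsilon_kV(u),\qquad\epsilon_k=\frac1{2(k+1)(k+2)}.\tag{14}$$

Set $\mu_k=2(k+1)/(k+2)$. Then $1\le\mu_k<2$ and $\mu_{k+1}=\mu_k+\mu_k\mu_{k+1}\epsilon_k$.

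We claim that for each $k$ there is a $\lambda_k$-admissible family $M_0,\dots,M_k$ with $\|M_v\|\le\mu_kV(v)$. This is trivial for $k=0$. Suppose it holds for $k$, and raise the cutoff to any $\lambda'\ge\lambda_k$. Equations (9), (12) and (14) give, by induction on $u\le k$,

$$\|M'_u\|\le(\mu_k+\mu_k\mu_{k+1}\epsilon_k)V(u)=\mu_{k+1}V(u).\tag{15}$$

Now take $\lambda'=\lambda_{k+1}$ and apply Lemma 2. The new matrix has norm at most $2\big(\tfrac25\sqrt{V(k+1)}+1\big)^2\le V(k+1)$. This proves the claim.

*Proof of Theorem 1* – Let $k=\lceil t/\tau\rceil$, padding the evolution with $H=0$ if needed. Raise the cutoff of the $k$th family beyond the diameter of the array. Then $P_{>\lambda'}=0$, and Eqs. (11) and (15) give

$$\max_iI_i(A(t))\le2V(k)\max_iI_i(A).$$

Let $\Pi_i$ project atom $i$ onto its initial state, and let $|\Psi_0\rangle$ be the initial product state. We have $1-\prod_i\Pi_i\le\sum_i(1-\Pi_i)$ and $(1-\Pi_i)(\mathbb E_iA)|\Psi_0\rangle=0$. Hence ${\rm Var}(A)\le\sum_iI_i(A)^2$ in this state for every Hermitian $A$.

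Every collective spin component has $I_i=1/2$. The uncertainty relation ${\rm Var}(J_\theta){\rm Var}(J_{\theta+\pi/2})\ge\langle J_y\rangle^2/4$ therefore gives

$$G\le\frac4N\max_\theta{\rm Var}(J_\theta)\le4V(k)^2\le\exp\!\big[80(112Jt+2)^\eta\big].$$

For $Jt\ge1$ this implies Eq. (3), because $80\cdot114^\eta<600$. For $Jt\le1$, Eq. (8) directly gives $G\le e^{224Jt}$, which also implies Eq. (3). ∎

*Light cone* – Let $A$ and $B$ act on single atoms a maximum-norm distance $r$ apart, and let $k=\lceil t/\tau\rceil\ge1$. If $\lambda'=r/(k+1)\ge\lambda_k$, raise the cutoff to $\lambda'$. The first term of Eq. (11) then vanishes at the site of $B$, and Eqs. (9) and (15) yield

$$\|[A(t),B]\|\le24\,k(k+1)V(k)\,\|A\|\|B\|/r.\tag{16}$$

If $\lambda'<\lambda_k$, the right-hand side exceeds $2\|A\|\|B\|$, so the bound holds trivially. Signalling over a distance $r$ thus requires $Jt\ge c(\ln r)^\Delta$. The broadcast of Section C attains this exponent.

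### B. Uniform couplings from dipolar interactions

Local pulses are a standard way to select couplings [20], and echoes have been proposed for implementing Ref. [12] with native interactions [21]. We need in addition to remove the dependence on distance. Write $Z_S=\sum_{i\in S}\sigma_i^z$.

**Lemma 3.** *Let $S_1,S'_1,S_2,S'_2,\dots$ be disjoint sets of atoms, with $S_c\cup S'_c$ inside a disc of radius $\varrho_c$, and let $\theta_c>0$. Then $\prod_c\exp(i\theta_cZ_{S_c}Z_{S'_c})$ can be implemented to any accuracy in any time $t\ge\max_c2\theta_c(\pi\varrho_c)^3/J$. All other atoms are left unchanged.*

*Proof.* Enlarge each disc so that $t=2\theta_c(\pi\varrho_c)^3/J$. We first express the generator as an average over random frames.

A global rotation turns the $xx$ term of Eq. (1) into $zz$. Conjugating each atom by $\sigma^z$ independently with probability $1/2$ then removes the $yy$ term on average. Next, conjugate by $\sigma^x$ the atoms carrying a label $\varepsilon_i=-1$, and choose the overall sign $s$. The average Hamiltonian is

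$$\bar H=-\frac J2\sum_{i<j}\frac{\overline{s\,\varepsilon_i\varepsilon_j}}{r_{ij}^3}\,\sigma_i^z\sigma_j^z.$$

For each $c$, draw three independent lines. Each has a uniform direction and a uniform offset in $[-\varrho_c,\varrho_c]$ from the centre of the disc. One such line separates atoms $i$ and $j$ with probability $r_{ij}\overline{|\cos\phi|}/(2\varrho_c)=r_{ij}/(\pi\varrho_c)$, which is Crofton's formula.

For $l=1,2,3$, let $\varepsilon_i^{(l)}=\pm1$ record the side of line $l$ on which atom $i$ lies. Let $\varepsilon_i^{(4)}$ be $+1$ on $S_c$ and $-1$ on $S'_c$. Draw a uniform subset $T\subseteq\{1,2,3,4\}$, common to all $c$, and independent uniform signs $\zeta_c$. Set

$$s=(-1)^{|T|},\qquad\varepsilon_i=\zeta_c\prod_{l\in T}\varepsilon_i^{(l)}\quad(i\in S_c\cup S_c').$$

Give every other atom its own independent uniform sign. All couplings then average to zero except those within one group $S_c\cup S_c'$. For these,

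$$\overline{s\,\varepsilon_i\varepsilon_j}=\prod_{l=1}^4\overline{\tfrac12\big(1-\varepsilon_i^{(l)}\varepsilon_j^{(l)}\big)}.$$

This equals $(r_{ij}/\pi\varrho_c)^3$ if one atom is in $S_c$ and the other in $S'_c$, and zero otherwise. Hence $-\bar Ht=\sum_c\theta_cZ_{S_c}Z_{S'_c}$.

The Hamiltonians being averaged lie in a real space of dimension less than $N^2$. By Carathéodory's theorem, $\bar H$ is a convex combination of at most $N^2$ of them. Cycle through these deterministically, with period at most $\delta$. Over one cycle, the true and target evolutions agree to first order, and each has a remainder of at most $(\|H_{\rm XY}\|\delta)^2/2$. The total error is at most $\|H_{\rm XY}\|^2\delta t\le49N^2J^2\delta t$. ∎

We choose $\delta$ so that the error of the whole sequence is at most $N^{-6}$ in norm. This needs polynomially many pulses. Until the end of Section D we treat the gates as exact.

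*Block gates* – Write $|0\rangle=|{\downarrow}\rangle$ and $|1\rangle=|{\uparrow}\rangle$. Call a set of qubits *aligned* if they are equal in every basis configuration present in the state. An aligned set carries one logical qubit.

Take two collections of disjoint aligned sets, each set containing at least $\nu$ atoms, all inside a disc of radius $\varrho$. Choose $\nu$ atoms from each set. Let $S$ and $S'$ be the chosen atoms of the two collections, and apply Lemma 3 with $\theta=\pi/(4\nu^2)$. Up to single-atom $z$ rotations, the result is a controlled-$Z$ (CZ) gate between every logical qubit of the first collection and every logical qubit of the second. This *block gate* is its own inverse and takes a time

$$t=\frac{\pi^4\varrho^3}{2J\nu^2}.\tag{17}$$

Block gates on disjoint atoms run simultaneously. With $\nu=1$, we obtain CZ gates between nearby atoms. Any unitary on a bounded cluster therefore takes a time $O(1/J)$, in parallel over disjoint clusters.

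### C. Broadcasting

*Nested blocks* – Let $\ell_0=1$ and $\ell_k=\lceil2^{(4/3)^k}\rceil$ for $k\ge1$. Then

$$\ell_{k+1}^3\le27\,\ell_k^4.\tag{18}$$

Consider a rectangular grid with sides in $[D,2D)$, where $D\ge2$, and let $k_*$ be the least index with $\ell_{k_*}\ge D$. The whole grid is the block of level $k_*$. Every integer that is at least $\ell$ is a sum of integers in $[\ell,2\ell)$. We can therefore divide each level-$(k+1)$ block into level-$k$ blocks with sides in $[\ell_k,2\ell_k)$, down to single grid sites. The depth satisfies

$$2^{k_*}\le2(\log_2D)^\Delta,\qquad3^{k_*}\le3(\log_2D)^4.\tag{19}$$

Divide the array into $4\times4$ *cells*, leaving $O(L)$ edge atoms idle. In each cell, designate five *storage* atoms, one atom of type A and one of type B.

The next lemma is the protocol of Tran *et al.* [12], written for our geometry. We use it only on regions of polylogarithmic size.

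**Lemma 4.** *Take the A atoms, or the B atoms, of a rectangle of cells with sides in $[D,2D)$. Suppose all are in $|0\rangle$ except one, the root. The map $a_0|0\rangle+a_1|1\rangle\mapsto a_0|0\cdots0\rangle+a_1|1\cdots1\rangle$, which spreads the root over these atoms, takes a time $O((\ln D)^4/J)$. So does its inverse.*

*Proof.* Suppose spreading over a level-$k$ block takes a time $t_k$. In a level-$(k+1)$ block, choose a new root in state $|+\rangle$ in every sub-block that lacks the given root. Spread all roots over their sub-blocks. Apply a block gate between the sub-block of the given root and all the others. The others are now in $|0\cdots0\rangle\pm|1\cdots1\rangle$, with the sign set by the given root. Unspread them, apply Hadamard gates to their roots, and spread again.

The block gate has $\nu=\ell_k^2$ and $\varrho\le6\ell_{k+1}$. By Eqs. (17) and (18), $t_{k+1}\le3t_k+O(1/J)$. Equation (19) gives the stated time. The inverse is the same list of gates in reverse order. ∎

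*Districts and rounds* – Let $K=2^b$ be the least power of two with $K\ge4\sqrt{N\ln N}+2$, so that $b=O(\ln N)$. Set

$$w=\lceil6b(\log_2L)^4\rceil,\qquad R=w^2,\qquad p=\lfloor R/\lceil\sqrt w\,\rceil\rfloor.$$

Then $p\ge w^{3/2}/4$, so $p^4\ge R^3/256$.

Divide the cells into a square grid of rectangular *districts* with sides in $[R,2R)$. This is possible for large $L$. In each district choose $w$ disjoint *patches* of $p\times p$ cells. One A atom in each patch is a *memory qubit*. The other A atoms and all B atoms rest in $|0\rangle$. A *layer* consists of one memory qubit from each district. From now on, nested blocks refer to the grid of districts.

A *round* is a time $O((\ln R)^4/J)=O((\ln\ln N)^4/J)$. In one round we can spread memory qubits over their patches, apply block gates, and unspread. Any collection of the following gates, acting on disjoint memory qubits, therefore fits into one round.

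(a) A CZ or CNOT between two memory qubits of one district. Here $\nu=p^2$ and $\varrho\le6R$.

(b) Within a level-$(k+1)$ block, the block gate between two layers, each of which is aligned on every level-$k$ sub-block. Here $\nu=\ell_k^2p^2$ and $\varrho\le12R\ell_{k+1}$.

In both cases Eq. (17) is $O(1/J)$. One round also suffices for a third operation.

(c) In each district, one memory qubit controls arbitrary unitaries on the storage atoms of every cell. To do this, copy it onto the B atom of its cell, spread over the B atoms of the district, apply the controlled unitaries, and undo the spreading and the copy.

*Two calls per scale* – The following construction uses the Hadamard duality between fan-out and parity [22].

**Lemma 5.** *For each $k\le k_*$ there is a resource state $\mathcal R_k$, occupying $2(3^k-1)$ layers, with two properties.*

*(i) Given $\mathcal R_k$, a circuit ${\rm Par}_k(\mathsf u\to\mathsf v)$ of $2^{k+1}-1$ rounds writes into every qubit of a blank layer $\mathsf v$ the parity of layer $\mathsf u$ over the level-$k$ block containing that qubit. It preserves the basis configuration of $\mathsf u$, and leaves in the resource layers a state that may depend on $\mathsf u$.*

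*(ii) $\mathcal R_k$ can be prepared from blank layers in at most $2^{k+2}$ rounds.*

*Proof.* For $k=0$, no resource is needed and ${\rm Par}_0$ is a CNOT in each district.

The resource $\mathcal R_{k+1}$ consists of three copies of $\mathcal R_k$, three blank layers $\mathsf y,\mathsf u',\mathsf v'$, and a layer $\mathsf g$. The layer $\mathsf g$ holds the GHZ state $|0\cdots0\rangle+|1\cdots1\rangle$ on each level-$k$ block. The number of layers is $3\cdot2(3^k-1)+4=2(3^{k+1}-1)$. The circuit ${\rm Par}_{k+1}$ has three stages.

1. Run ${\rm Par}_k(\mathsf u\to\mathsf y)$ with the first copy. The layer $\mathsf y$ is now aligned on each sub-block and holds the parity of that sub-block.
2. Apply gate (b) between $\mathsf y$ and $\mathsf g$. Each GHZ state becomes $|0\cdots0\rangle+(-1)^Y|1\cdots1\rangle$, where $Y$ is the parity of $\mathsf u$ over the whole level-$(k+1)$ block. Apply a Hadamard gate to every qubit of $\mathsf g$. On each sub-block, $\mathsf g$ is now a superposition of strings that all have parity $Y$.
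3. Run ${\rm Par}_k(\mathsf g\to\mathsf v)$ with the second copy. Every qubit of $\mathsf v$ now equals $Y$.

This takes $2(2^{k+1}-1)+1=2^{k+2}-1$ rounds, which proves (i).

Suppose $\mathsf v$ is subsequently used only as a control. Then running the gates in reverse order undoes the circuit and restores the resource. Indeed, each basis configuration of $\mathsf u$ retraces its forward evolution, so the alignment required by gate (b) still holds.

For (ii), prepare the three copies of $\mathcal R_k$ simultaneously. In one district of each level-$k$ block, put the qubit of $\mathsf u'$ into $|+\rangle$. Run ${\rm Par}_k(\mathsf u'\to\mathsf v')$ with the third copy. Copy $\mathsf v'$ onto $\mathsf g$ with CNOT gates, and undo ${\rm Par}_k$. Clear $\mathsf u'$ with a CNOT from $\mathsf g$ in each chosen district. This leaves the required GHZ states in $\mathsf g$ and adds $2^{k+2}$ rounds, for a total of at most $2^{k+3}$. ∎

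*Broadcasting a register* – By Eq. (19), the $w$ layers accommodate $b$ independent copies of $\mathcal R_{k_*}$, each with its own layers $\mathsf u$ and $\mathsf v$. The $b$ qubits of the $\mathsf u$ layers in one corner district form a *register*, with bits $x_0,\dots,x_{b-1}$. All other memory qubits are blank.

Prepare the resources and run all $b$ copies of ${\rm Par}_{k_*}$ simultaneously. Every district now holds a copy of every $x_j$. Apply operation (c) once for each $j$, then undo the parity circuits and the preparation. For arbitrary unitaries $U_{c,j}$ on the storage atoms of cell $c$, this implements

$$\prod_{j=0}^{b-1}\prod_c(U_{c,j})^{x_j}\tag{20}$$

in $O(2^{k_*}+b)=O((\ln N)^\Delta)$ rounds. All A and B atoms outside the register return to $|0\rangle$.

### D. Squeezing sequence

Phase estimation of $J_z$, followed by a measurement, has been used to prepare Dicke and squeezed states [23,9]. Here the register is never measured. Its value is stored as a magnetization that compensates that of the other atoms.

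*Allocation of atoms* – Assign to bit $j$ a set of $2^j$ *reserve* atoms. The set consists of the register qubit itself and one storage atom from each of $2^j-1$ further cells. Choose all these cells distinct, so that there are $K-1$ of them. The remaining cells are *data* cells. Together they contain

$$n=16\big(\lfloor L/4\rfloor^2-K+1\big)=N-O(\sqrt{N\ln N})$$

atoms.

The state $|+\rangle^{\otimes16}$ is permutation symmetric, so it can be compressed into five qubits [25]. This frees the A and B atoms of the data cells for communication.

*Sequence* – Let $c_0=\cos\vartheta$, $c_{\pm1}=\sin\vartheta/\sqrt2$, and $c_m=0$ otherwise.

1. Prepare the storage atoms of each data cell in $\sum_{n_c=0}^{16}2^{-8}\binom{16}{n_c}^{1/2}|n_c\rangle$. Prepare the register in $\sum_mc_m|m+1\rangle$, which involves only its two lowest bits.

2. Add $(n+K)/2-1-\sum_cn_c$ to the register modulo $K$, using Fourier addition [24]. After a quantum Fourier transform, the constant is added by single-qubit phases. The sum is subtracted by Eq. (20), with $U_{c,j}|n_c\rangle=e^{-2\pi i2^jn_c/K}|n_c\rangle$ on data cells and the identity elsewhere. Then invert the Fourier transform.

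3. Use Eq. (20) again, now with bit flips, to copy each register bit onto its other reserve atoms. A register value $x$ now corresponds to exactly $x$ reserve atoms pointing up.

4. In each data cell, map $|n_c\rangle|0\rangle^{\otimes11}$ to the 16-atom Dicke state with $n_c$ atoms up. Of the $N-n-K+1$ atoms that are neither data nor reserve, flip $(N-n-K)/2$ to $|{\uparrow}\rangle$. This number is an integer because $N$, $n$ and $K$ are even.

The Fourier transforms use $O(b^2)$ gates of type (a). Since $\Delta>2$, the whole sequence takes $O((\ln N)^\Delta)$ rounds, which is Eq. (4). Omitting the atoms in fixed $\sigma^z$ eigenstates, the final state is

$$|\Psi\rangle=2^{-n/2}\sum_{z\in\{0,1\}^n}\sum_mc_m\,|z\rangle\,\Big|\,m+\tfrac{n+K}2-|z|\ \ ({\rm mod}\ K)\Big\rangle_{\rm res},\tag{21}$$

where $|z|$ counts the data atoms pointing up. Terms with different $(z,m)$ are orthogonal.

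*Variance* – If $\big||z|-n/2\big|\le K/2-2$, no reduction modulo $K$ occurs. The total number of up atoms is then $N/2+m$, so $J_z=m$. By Hoeffding's inequality, the other strings have total weight at most

$$2\exp\!\big[-2(K/2-1)^2/n\big]\le2N^{-8}.$$

Therefore ${\rm Var}(J_z)\le\langle J_z^2\rangle\le\sin^2\vartheta+N^{-6}$.

*Spin length* – Raising a data atom with the reserve held fixed maps the term labelled $m$ to a term labelled $m+1$. Half of the strings have that atom down, so

$$\langle\sigma_i^x\rangle=\sum_mc_mc_{m+1}=\sqrt2\,\sin\vartheta\cos\vartheta.$$

The reserve atom of bit $0$ has the same expectation value. Raising it also maps $m$ to $m+1$, and it is down for half of the strings. Every other atom is either in a $\sigma^z$ eigenstate or aligned with another atom, so it contributes zero. All amplitudes are real, so $\langle J_y\rangle=0$. A final global rotation about $z$ turns the mean spin onto the $y$ axis and gives

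$$\langle J_y\rangle=\frac{(n+1)\sin\vartheta\cos\vartheta}{\sqrt2},\qquad\xi_R^2\le\frac{2N}{(n+1)^2\cos^2\vartheta}\Big(1+\frac{N^{-6}}{\sin^2\vartheta}\Big).$$

The norm error $N^{-6}$ from Section B changes first moments by $O(N^{-5})$ and second moments by $O(N^{-4})$. Since $\sin^2\vartheta\ge N^{-1/2}/2$ and $n=N-O(\sqrt{N\ln N})$, Eq. (5) follows. This proves Theorem 2. ∎

### E. Prescribed gain and fixed sign

*Proof of the Corollary* – The lower bound is Theorem 1, since the pair terms of $\pm H_{\rm XY}$ have norm $J/r_{ij}^3$.

For the upper bound, enlarge $L_0$ so that Theorem 2, with its smallest $\vartheta$, gives $N{\rm Var}(J_z)/\langle J_y\rangle^2\le2.9/N$. Let $L'$ be the least even integer with $L'\ge\max(L_0,\sqrt{12G})$. If $L'\ge L$, run the sequence on the whole array.

Otherwise, run it simultaneously on $\lfloor L/L'\rfloor^2$ disjoint tiles of side $L'$. Lemma 3 decouples the tiles to any accuracy. Put the leftover atoms in $\sigma^z$ eigenstates, half of them up. Variances and mean spins add, and the tiles cover at least a quarter of the array. Hence $\xi_R^2\le12/L'^2\le1/G$. In both cases the duration is $O((\ln G)^\Delta(\ln\ln G)^4/J)$. ∎

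*Without sign reversal* – Sign reversal enters only through the block gate. Suppose instead that $s=+1$ throughout. Take two aligned sets and give all their atoms one common random sign $\zeta$, independent of all other signs. The couplings inside each set then contribute only a global phase. The couplings between the sets add up to at least $\nu^2/(2\varrho)^3$. Running for the appropriate time gives one logical CZ in $O(\varrho^3/(J\nu^2))$, and disjoint pairs of sets can be treated simultaneously.

A block gate between two collections of at most $m$ sets is a product of at most $m$ such matchings. At level $k+1$ we have $m\le4\ell_{k+1}^2/\ell_k^2$, so the gate takes $O(\ell_{k+1}^5/(J\ell_k^6))$. This is $O(1/J)$ if we choose $\ell_k=\lceil2^{(6/5)^k}\rceil$ for $k\ge1$.

The exponents in Eq. (19) become $\ln2/\ln(6/5)<3.802$ and $\ln3/\ln(6/5)<7$. Replacing the power $4$ by $7$ in the definition of $w$ and in the cost of a round leaves the rest of the construction unchanged. Equation (5) is then reached under $+H_{\rm XY}$ alone, in a time $O((\ln N)^{3.81}/J)$.
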